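\documentclass[a4paper,fleqn,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\setlist[enumerate,1]{label={(\roman*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\round}[1]{\lfloor #1\rceil}
\newcommand{\norm}[2][]{\lVert #2\rVert_{#1}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Orthogonal subspaces of linear dimension and the size of the quantum chromatic gap}
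\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the orthogonality graph on the $d$-dimensional subspaces of $\R^n$ has chromatic number $2^{\Theta(n)}$, uniformly for $1\le d\le n/240$. This extends the exponential bound of Frankl and Wilson from lines to subspaces of linear dimension. The lower bound is attained on finite subgraphs that have a quantum coloring with a bounded number of colors. As a consequence, there are graphs on $N$ vertices whose quantum chromatic number is at most an absolute constant and whose fractional chromatic number is at least $\exp(c\sqrt{\log N/\log\log N})$.
\end{abstract}

\section{Introduction}

In the coloring game on a graph $\Gamma$, two separated players receive a vertex each and answer with a color. They win if equal vertices get equal colors and adjacent vertices get different ones. Classical players need $\chi(\Gamma)$ colors to win with certainty. The number needed by players who share entanglement is the quantum chromatic number $\chi_q(\Gamma)$ \cite{cameron}. The two can be far apart: for $n$ divisible by $4$, the orthogonality graph on $\{\pm1\}^n$ has a quantum coloring with $n$ colors \cite{bcw,bct,avis}, while its chromatic number is exponential in $n$ by the theorems of Frankl and Wilson \cite{fw} and Frankl and R\"odl \cite{fr}.

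In this example both parameters tend to infinity. The stronger form of the question asks how large $\chi$ can be when $\chi_q$ stays bounded. In \cite{ciardo} Ciardo showed that it can be arbitrarily large, assuming a pseudo-telepathy version of Khot's $d$-to-$1$ conjecture. Our concern is the rate of growth. For a graph on $N$ vertices with $\chi_q\le k$, the vector chromatic number is at most $k$ \cite{mr}, so the rounding of Karger, Motwani and Sudan \cite{kms} gives $\chi\le N^{1-\Omega(1/k)}$ for large $N$.

Behind this question there is a geometric one. Each color of a quantum coloring assigns subspaces to the vertices, orthogonal ones to adjacent vertices, and on average these fill a fraction $1/k$ of the space. One is thus led to the orthogonality graph on the $d$-dimensional subspaces of an $n$-dimensional space with $n/d$ bounded, which also underlies the projective rank of Man\v{c}inska and Roberson \cite{mr}. Its chromatic number is at most exponential in $n$. The lower bounds of \cite{fw,fr} concern $d=1$, where orthogonality is a single equation, whereas here it is a system of $\Omega(n^2)$ equations. The closest analytic result known to us is the sampling theorem of Klartag and Regev \cite{kr}, which applies to subspaces of linear dimension and to subsets of the sphere of measure $e^{-O(n^{1/3})}$.

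In this work, we show that the exponential upper bound has the right order for all $d\le n/240$, and deduce that for absolute constants $k$ and $c>0$ and every large $N$ there is a graph $\Gamma$ on $N$ vertices with
\begin{equation}\label{eq:main}
\chi_q(\Gamma)\le k\qquad\text{and}\qquad\chi(\Gamma)\ge\chi_f(\Gamma)\ge\exp\left(c\sqrt{\frac{\log N}{\log\log N}}\right),
\end{equation}
where $\chi_f$ is the fractional chromatic number. The bound is unconditional. The growth in the dimension $n$ is optimal up to the constant in the exponent, but we do not know whether the growth in $N$ is optimal, and our value of $k$ is very large. In Section~\ref{sec:colorings} we recall the definitions and show how to obtain a quantum coloring from measurements that need not be projective. In Section~\ref{sec:matrices} we prove that every set of integer matrices of probability at least $2/3$ contains an exactly orthogonal pair. In Section~\ref{sec:subspaces} we extend this to sets of exponentially small probability, by showing that a random subspace of three times the dimension almost always contains a member of such a set. In Section~\ref{sec:measurements} we construct the measurements and prove \eqref{eq:main}.

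\section{Quantum colorings}\label{sec:colorings}

We use the standard operator form of the definition \cite{cameron,mr}.
\begin{definition}
A quantum $k$-coloring of a graph $\Gamma$ is a family of orthogonal projections $P_{x,1},\ldots,P_{x,k}$ ($x\in V(\Gamma)$) on a common nonzero finite-dimensional Hilbert space such that $\sum_iP_{x,i}=I$ for every $x$, and $P_{x,i}P_{y,i}=0$ for every edge $xy$ and every $i$. The least possible $k$ is $\chi_q(\Gamma)$.
\end{definition}
An $(n,d)$-representation of $\Gamma$, where $d\ge1$, assigns to each vertex $x$ a $d$-dimensional subspace $W_x\subseteq\C^n$ so that $W_x\perp W_y$ for every edge $xy$. The projective rank is the infimum of $n/d$ over all such representations. Our lower bounds on $\chi_f$ will come from the following observation: if every independent set has probability at most $\alpha$ under some distribution on the vertices, then $\chi\ge\chi_f\ge1/\alpha$.

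\begin{proposition}\label{prop:upper}
If $\Gamma$ has an $(n,d)$-representation, then $\chi(\Gamma)\le5^{2n}$.
\end{proposition}
\begin{proof}
The unit sphere of $\C^n$ has a $\frac12$-net of size at most $5^{2n}$. Choose a unit vector in each $W_x$ and color $x$ by a closest point of the net. Unit vectors at distance at most $1$ are not orthogonal.
\end{proof}

If $V$ is a unitary, then the subspaces $VW_x$ again form a representation and could serve as one color. The difficulty is that at each vertex the colors have to be mutually orthogonal and fill the space exactly. The next lemma removes the first requirement. It uses Naimark's dilation, with the auxiliary space taken from a second copy of the system.
\begin{lemma}\label{lem:dilation}
Let $(W_x)$ be an $(n,d)$-representation of $\Gamma$ with $p=d/n<1$, and let $V_1,\ldots,V_J$ be unitaries on $\C^n$. Suppose that for every vertex $x$ there are positive semidefinite operators $A_{x,1},\ldots,A_{x,J}$ with $\ran A_{x,j}\subseteq V_jW_x$ and $\sum_jA_{x,j}=I$. If $r$ is a positive integer with $J(1-p)^r\le p$, then $\chi_q(\Gamma)\le2J+r-1$.
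\end{lemma}
\begin{proof}
Let $\mathcal H=(\C^n)^{\otimes(r+1)}$. Fix $x$ and write $W=W_x$. Then $\mathcal H$ is the orthogonal direct sum of the subspaces
\begin{equation}
F_i=(W^\perp)^{\otimes(i-1)}\otimes W\otimes(\C^n)^{\otimes(r+1-i)}\quad(1\le i\le r),\qquad L=(W^\perp)^{\otimes r}\otimes\C^n,
\end{equation}
and $J\dim L\le\dim F_1$. The operators $A'_j=I\otimes A_{x,j}$ on $L$ sum to the identity, so $R\psi=((A'_j)^{1/2}\psi)_{j=1}^J$ is an isometry from $L$ to $L^{\oplus J}$. Enlarge the first summand of $L^{\oplus J}$ so that the total dimension becomes $\dim L+\dim F_1$, and extend $R$ to a unitary $\tilde R$ from $L\oplus F_1$ onto the enlarged space. The preimages $K_1,\ldots,K_J$ of the summands form an orthogonal decomposition of $L\oplus F_1$. If $\varphi$ is in the $j$th summand, then the $L$-component of $\tilde R^*\varphi$ is $R^*\varphi\in\ran A'_j$. Therefore
\begin{equation}\label{eq:colorrange}
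K_j\subseteq\left((\C^n)^{\otimes r}\otimes V_jW_x\right)\oplus\left(W_x\otimes(\C^n)^{\otimes r}\right).
\end{equation}

Now decompose $\mathcal H\oplus\mathcal H$ into the subspaces $K_j$, their images under the exchange of the two copies of $\mathcal H$, and the subspaces $F_i\oplus F_i$ for $2\le i\le r$. These are the $2J+r-1$ colors at $x$. For adjacent vertices the right hand sides of \eqref{eq:colorrange} are orthogonal. So are the spaces $F_i\oplus F_i$, because of the $i$th tensor factor.
\end{proof}

\section{Random integer matrices}\label{sec:matrices}

From now on $n=240d$ and $D=3d=n/80$, unless stated otherwise, and $n$ is sufficiently large. An event holds with high probability if its probability is $1-o(1)$ as $n\to\infty$. For a matrix, $\norm{\cdot}$ is the operator norm, $\norm[2]{\cdot}$ the Hilbert--Schmidt norm, $\norm[\infty]{\cdot}$ the largest absolute value of an entry, and $\norm[1]{\cdot}$ the sum of the absolute values of the entries. Entrywise rounding to the nearest integer is denoted by $\round{\cdot}$, and $e(t)=e^{2\pi it}$. A Gaussian matrix has independent standard real normal entries. We will use the following standard facts.
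\begin{enumerate}[label={(G\arabic*)}]
\item\label{it:singular} If $a\le b$, then the singular values of an $a\times b$ or $b\times a$ Gaussian matrix are within $\sqrt a+t$ of $\sqrt b$, except with probability at most $2e^{-t^2/2}$ \cite{ds}.
\item\label{it:concentration} A $1$-Lipschitz function of a standard Gaussian vector has variance at most $1$. A deviation of at least $t$ in a given direction from its mean, or from its median, has probability at most $e^{-t^2/2}$ \cite{ledoux}.
\item\label{it:wishart} If $G$ is a $b\times D$ Gaussian matrix with $b\ge D$, then $W=G^\T G$ has density proportional to $(\det W)^{(b-D-1)/2}e^{-\tr W/2}$ \cite{muirhead}.
\end{enumerate}

For $s\ge10$, let $\mu_s$ be the distribution of $\round{sg}$, where $g$ is standard normal. Its atoms are at most $1/s$, and translation by $a\in\Z$ changes it by at most $\lvert a\rvert/(2s)$ in total variation. The case $a=1$ implies that
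\begin{equation}\label{eq:mus}
\mu_s(b+\ell\Z)\le\frac23\quad(b\in\Z,\ \ell\ge2),\qquad\Big\lvert\sum_{b\in\Z}\mu_s(b)e(b\theta)\Big\rvert\le\frac{1}{4s\dist(\theta,\Z)}.
\end{equation}
We write $\mu_s^{a\times b}$ for the distribution of an $a\times b$ matrix with independent entries distributed as $\mu_s$.

\subsection{Short solutions}

\begin{definition}
A matrix $Y\in\Z^{(n/2)\times D}$ is solvable if for every $b\in\Z^D$ with $\norm[\infty]{b}\le n^{1010}$ there is $z\in\Z^{n/2}$ with $Y^\T z=b$ and $\norm[\infty]{z}\le n^{300}$.
\end{definition}
The exponents here and below only serve to separate scales. Properties of this kind are familiar from leftover hash lemmas over the integers \cite{aghs}. The version we need follows from the pigeonhole argument of Siegel's lemma.
\begin{lemma}\label{lem:solvable}
Let $\tau=n^{950}$, let $B\in\Z^{(n/2)\times D}$ satisfy $\norm[\infty]{B}\le n^{1002}$, and let $K\sim\mu_\tau^{(n/2)\times D}$. Then $B+K$ is solvable with high probability, uniformly in $B$.
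\end{lemma}
\begin{proof}
With high probability $Y=B+K$ has entries at most $2n^{1002}$ in absolute value. Let $y$ be its $j$th column, and condition on values of the other columns that satisfy this bound. Let $\mathcal Z$ be the set of integer vectors $z$ with $\norm[\infty]{z}\le n^{100}$ that are orthogonal to the other columns.

Given a set of $n/4$ coordinates, there are $n^{25n}=n^{2000D}$ vectors with entries in $\{1,\ldots,n^{100}\}$ on this set and zero elsewhere. Their lists of inner products with the other columns take at most $n^{1104D}$ values. Taking differences within the largest fiber, we find at least $\tau$ elements of $\mathcal Z$ supported on the given set. In particular there is a primitive one, i.e.\ one whose entries have no common divisor.

Let $S=\{\langle y,z\rangle:z\in\mathcal Z\}$, a symmetric set containing $0$. Two distinct elements of $\mathcal Z$ give the same value with probability at most $1/\tau$. Among $\tau$ fixed elements, the expected number of ordered pairs with equal values is thus at most $2\tau$. By the Markov and Cauchy--Schwarz inequalities, $\lvert S\rvert\ge\tau/n^2=n^{948}$ except with probability at most $2/n^2$.

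For a prime $\ell$, choose successively primitive vectors $z^{(1)},\ldots,z^{(n/4)}\in\mathcal Z$ and coordinates $i_1,\ldots,i_{n/4}$ such that $z^{(a)}$ vanishes at $i_1,\ldots,i_{a-1}$ and is nonzero modulo $\ell$ at $i_a$. The congruences $\langle y,z^{(a)}\rangle\equiv0$ determine $y_{i_1},\ldots,y_{i_{n/4}}$ modulo $\ell$ from the other entries of $y$. By \eqref{eq:mus}, the probability that $S\subseteq\ell\Z$ for some prime $\ell\le n^{1103}$ is at most $n^{1103}(2/3)^{n/4}$.

It follows that with high probability, simultaneously for all $j$, we have $\lvert S\rvert\ge n^{948}$, $s:=\max S\le n^{1103}$ and $\gcd S=1$. The image of $S$ in $\Z/s\Z$ is then a symmetric generating set with at least $\lvert S\rvert/3$ elements. Its Cayley graph has diameter at most $9s/\lvert S\rvert\le9n^{155}$, since the closed neighborhoods of every third vertex on a shortest path are disjoint. An integer $b$ with $\lvert b\rvert\le n^{1010}$ is therefore a sum of at most $9n^{155}$ elements of $S$ and at most $9n^{155}+\lvert b\rvert/s\le10n^{155}$ further terms $\pm s$. This gives a solution of $Y^\T z=be_j$ with $\norm[\infty]{z}\le19n^{255}$. Adding such solutions over $j$ proves the lemma.
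\end{proof}

\subsection{Orthogonal pairs}

Let $\Sigma$ be a diagonal $D\times D$ matrix with diagonal entries in $[n^{970},n^{1000}]$, and let $\mu_\Sigma$ be the distribution of $\round{G\Sigma}$ for an $n\times D$ Gaussian matrix $G$.
\begin{proposition}\label{prop:pairs}
Every set $\mathcal B\subseteq\Z^{n\times D}$ with $\mu_\Sigma(\mathcal B)\ge2/3$ contains matrices $X,Y$ with $X^\T Y=0$.
\end{proposition}
\begin{proof}
We construct a random orthogonal pair whose marginals are both close to $\mu_\Sigma$. Call a real $n\times D$ matrix $Y$ well conditioned if the singular values of $\hat Y=Y\Sigma^{-1}$ lie in $[\sqrt n/2,2\sqrt n]$. Such a matrix has $\norm[\infty]{Y}\le n^{1001}$. Define
\begin{equation}
\psi(Y)=e^{-\norm[2]{\hat Y}^2/2}\cdot\det(Y^\T Y)^{D/2}.
\end{equation}
The logarithms of the two factors have gradients $-\hat Y$ and $D\hat Y(\hat Y^\T\hat Y)^{-1}$ with respect to $\hat Y$. Both have Hilbert--Schmidt norm $O(n)$ as long as the singular values of $\hat Y$ are of order $\sqrt n$. Consequently:
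\begin{itemize}
\item[$(*)$] if $Y$ is well conditioned and $\norm[2]{Y'-Y}\le n^{960}$, then replacing $Y$ with $Y'$ multiplies each factor of $\psi$ by $1+O(n^{-9})$.
\end{itemize}

Call an integer matrix $X$ good if it is well conditioned and its upper and lower halves $X_1,X_2$ are solvable. Adding an independent matrix with distribution $\mu_\tau^{n\times D}$ changes $\mu_\Sigma$ by $o(1)$ in total variation. By Lemma~\ref{lem:solvable} and \ref{it:singular}, $X\sim\mu_\Sigma$ is therefore good with high probability.

For good $X$, let $X^\perp=\ker X^\T\subseteq\R^n$ and $\Lambda_X=X^\perp\cap\Z^n$. The map $X^\T:\Z^n\to\Z^D$ is onto, so $X\Z^D$ is a primitive sublattice, and its orthogonal lattice $\Lambda_X$ has the same covolume $\det(X^\T X)^{1/2}$. Every $y\in X^\perp$ is within $n^{301}$ of $\Lambda_X$, because $\norm[\infty]{X^\T\round y}\le n^{1002}$ and solvability lets us correct $\round y$.

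Draw $X$ from $\mu_\Sigma$ conditioned on being good. Then draw $Y^*\in(X^\perp)^D$ with density $\psi/I_0$, where the normalizing constant $I_0$ does not depend on $X$, by rotation invariance. Let $Y$ be obtained by moving each column of $Y^*$ to the closest point of $\Lambda_X$. Thus $X^\T Y=0$. In \ref{it:wishart}, the factor $(\det W)^{D/2}$ changes $b=n-D$ to $b=n$, so $Y^*\Sigma^{-1}$ has the singular values of an $n\times D$ Gaussian matrix. Hence $Y^*$ and $Y$ are well conditioned with high probability.

We claim that $Y$ is good with high probability. By \ref{it:singular}, we may condition on a value of $X$ for which $X_1\Sigma^{-1}$ and $X_2\Sigma^{-1}$ have all singular values at least $\sqrt n/2$. For $a\in\Z^{n/2}$ there is then a real $w$ with $X_1^\T a+X_2^\T w=0$ and $\norm w\le4\norm a$. Rounding $w$ and using that $X_2$ is solvable, we get a vector in $\Lambda_X$ with upper half $a$ and norm at most $5\norm a+n^{301}$. Therefore every $K\in\Z^{(n/2)\times D}$ with $\norm[2]{K}\le n^{952}$ is the upper half of some $\tilde K\in\Lambda_X^D$ with $\norm[2]{\tilde K}\le n^{953}$. By $(*)$, the distributions of $Y^*$ and $Y^*+\tilde K$ differ by $o(1)$ in total variation, and so do those of $Y$ and $Y+\tilde K$. Averaging over an independent $K\sim\mu_\tau^{(n/2)\times D}$ shows that the upper half $Y_1$ is $o(1)$-close in distribution to $Y_1+K$, which is solvable with high probability by Lemma~\ref{lem:solvable}. The same argument applies to the lower half, and the claim follows.

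If $X_0,Y_0$ are good and $X_0^\T Y_0=0$, then $(*)$, applied to the unit cube around $X_0$ and to the Voronoi cell of $Y_0$ in $\Lambda_{X_0}^D$, gives
\begin{equation}
\begin{split}
\Pr(X=X_0,Y=Y_0)
 & =(1+o(1))\,C\,e^{-\norm[2]{\hat X_0}^2/2}\cdot\det(X_0^\T X_0)^{D/2}\,\psi(Y_0)\\
 & =(1+o(1))\,C\,\psi(X_0)\psi(Y_0)
\end{split}
\end{equation}
uniformly, where $C$ does not depend on $X_0,Y_0$. The last expression is symmetric, and the good pairs have total probability $1-o(1)$. Therefore $\Pr(Y\in\mathcal B)=\Pr(X\in\mathcal B)+o(1)\ge2/3-o(1)$, and the two events intersect.
\end{proof}

\section{Orthogonal subspaces}\label{sec:subspaces}

Set
\begin{equation}
Q=n^{1000},\qquad q_2=n^{990},\qquad\sigma=n^{980},\qquad q_1=n^{970},\qquad\mu=\mu_Q^{n\times d}.
\end{equation}
Given a set $A$ with $\mu(A)\ge e^{-cn}$, we will move a typical matrix into $A$ by adding to its columns integer combinations of $2d$ random vectors. Half of these vectors are used to reach a region where $A$ is not too sparse, and the other half to hit $A$ exactly.

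\subsection{Reaching a set along a random subspace}

The first step is a statement about the standard Gaussian measure $\gamma$. The proof uses F\"ollmer's drift \cite{follmer,lehec}, projected to the random subspace. The It\^o and Girsanov formulas can be found in \cite{ry}.
\begin{lemma}\label{lem:steering}
Fix $\eta\in(0,1]$. Let $E$ be a random subspace of $\R^m$, with orthogonal projection $\Pi$, such that
\begin{equation}\label{eq:spread}
\Pr\left(\norm{\Pi v}^2<\eta\norm v^2\right)\le e^{-T}\qquad\text{for every }v\in\R^m.
\end{equation}
Let $A\subseteq\R^m$ be a Borel set with $\gamma(A)\ge e^{-\eta^2T/16}$, and let $G\sim\gamma$ be independent of $E$. Then for every $\delta>0$ the probability that $\dist(G+E,A)<\delta$ is $1-o(1)$ as $T\to\infty$, uniformly in $m$, $E$, $A$ and $\delta$.
\end{lemma}
\begin{proof}
Let $\kappa=\eta^2T/2$, and let $B$ be a standard Brownian motion independent of $E$. We include $E$ in the filtration at time $0$. For $s<1$ put
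\begin{equation}
h(s,x)=\log\Pr(x+B_{1-s}\in A)\le0,\qquad v_s=\nabla_xh(s,B_s),\qquad I_s=\int_0^s\norm{v_t}^2\,dt.
\end{equation}
For a small $\epsilon>0$, let $\zeta$ be the minimum of $1-\epsilon$ and the first time when $I_s=\kappa$. Since $e^{h(s,B_s)}$ is a martingale, It\^o's formula gives
\begin{equation}\label{eq:ito}
h(\zeta,B_\zeta)=\log\gamma(A)+\int_0^\zeta\langle v_s,dB_s\rangle-\frac12I_\zeta.
\end{equation}
Let $J$ be the integral of $\norm{v_s}^2$ over those $s\le\zeta$ for which $\norm{\Pi v_s}^2<\eta\norm{v_s}^2$. As $v$ and $\zeta$ are independent of $E$, assumption \eqref{eq:spread} implies $\Pr(J>1)\le\E J\le\kappa e^{-T}$.

Set $u_s=\eta^{-1}\Pi v_s$ for $s\le\zeta$ and $u_s=0$ afterwards, so that $\int_0^1\norm{u_s}^2ds\le T/2$. Let $\widetilde\Pr$ be the probability measure with density
\begin{equation}
\rho=\exp\left(\int_0^1\langle u_s,dB_s\rangle-\frac12\int_0^1\norm{u_s}^2\,ds\right).
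\end{equation}
Then $\E\rho^2\le e^{T/2}$, and the Cauchy--Schwarz inequality yields $\widetilde\Pr(J>1)\le(\kappa e^{-T/2})^{1/2}$. By Girsanov's theorem, under $\widetilde\Pr$ the process $\tilde B_s=B_s-\int_0^su_t\,dt$ is a Brownian motion independent of $E$, and the distribution of $E$ is unchanged. The integral $M=\int_0^\zeta\langle v_s,d\tilde B_s\rangle$ has second moment at most $\kappa$ under $\widetilde\Pr$. Thus with $\widetilde\Pr$-probability $1-o(1)$ we have $J\le1$ and $\lvert M\rvert\le\kappa/8$.

Since $\int_0^\zeta\langle v_s,u_s\rangle ds\ge I_\zeta-J$ and $\log\gamma(A)\ge-\kappa/8$, on this event \eqref{eq:ito} gives
\begin{equation}
0\ge h(\zeta,B_\zeta)\ge-\frac\kappa4-1+\frac12I_\zeta.
\end{equation}
For large $T$ this forces $I_\zeta<\kappa$, hence $\zeta=1-\epsilon$, and also $h(1-\epsilon,B_{1-\epsilon})\ge-\kappa$. Markov's inequality for the squared length of a Brownian increment now shows that $\dist(B_{1-\epsilon},A)^2\le\epsilon me^\kappa$. Choose $\epsilon$ so small that this is less than $\delta^2/4$ and $\widetilde\Pr(\norm{\tilde B_1-\tilde B_{1-\epsilon}}>\delta/2)\le1/\kappa$. As $B_{1-\epsilon}-\tilde B_{1-\epsilon}\in E$, we conclude that $\dist(\tilde B_1+E,A)<\delta$ with $\widetilde\Pr$-probability $1-o(1)$. Under $\widetilde\Pr$ the pair $(\tilde B_1,E)$ is distributed as $(G,E)$.
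\end{proof}

\begin{lemma}\label{lem:spread}
Let $U\sim\mu_{q_1}^{n\times d}$. The subspace $E=U\R^{d\times d}$ of $\R^{n\times d}$ satisfies \eqref{eq:spread}, for the Hilbert--Schmidt norm, with $\eta=1/3840$ and $T=d/10$.
\end{lemma}
\begin{proof}
Write $U=q_1(G+\Delta)$ with $G$ Gaussian and $\norm\Delta\le1$, and let $\norm[2]{v}=1$. The projection $\Pi$ projects each column of $v$ to the column space of $U$, therefore
\begin{equation}
\norm[2]{\Pi v}\ge\frac{\norm[2]{U^\T v}}{\norm U}\ge\frac{\norm[2]{G^\T v}-1}{\norm G+1}.
\end{equation}
The function $G\mapsto\norm[2]{G^\T v}$ is $1$-Lipschitz and has second moment $d$. By \ref{it:concentration}, the numerator is at least $\sqrt d/2$ except with probability $e^{-d/9}$. By \ref{it:singular}, the denominator is at most $2\sqrt n$ except with probability $2e^{-d/2}$. Finally, $d/(16n)=1/3840$.
\end{proof}

\subsection{Hitting a set exactly}

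The second step shows that adding combinations of $d$ random vectors turns $A$ into a set that almost fills many small neighborhoods.
\begin{lemma}\label{lem:filling}
Let $0<c\le10^{-3}$ and $\mu(A)\ge e^{-cn}$. With high probability over $U\sim\mu_{q_2}^{n\times d}$, uniformly in $A$, the set
\begin{equation}
A_U=\left\{X\in\Z^{n\times d}:\Pr_{K\sim\mu_\sigma^{n\times d}}\left(X+K\in A+U\Z^{d\times d}\right)\ge0.99\right\}
\end{equation}
satisfies $\mu(A_U)\ge e^{-3cn}$.
\end{lemma}
\begin{proof}
The matrices with $\norm[2]{X}>Qn$ have probability $e^{-\Omega(n^2)}$. Remove them from $A$, and let $\alpha\ge e^{-cn}/2$ be the probability of what remains. With high probability $\norm[2]{U}\le q_2n$, which we assume in the pointwise estimates below.

Let $\nu_U$ be the distribution of $UV$ for uniformly random $V\in\{0,1\}^{d\times d}$, and consider the functions $f=1_A\sqrt\mu$ and $g=f*\nu_U$ on $\Z^{n\times d}$. The support of $g$ lies in $A+U\Z^{d\times d}$. Since $\norm[2]{UV}\le n^{992}$, we have $\frac12\le\mu(X+UV)/\mu(X)\le2$ for $X\in A$. It follows that $g^2\le2\mu$ and $\langle g,\sqrt\mu\rangle\ge\alpha/\sqrt2$. Therefore $\norm[\ell^2]{g}^2\ge\alpha^2/2$, and the probability distribution $\pi=g^2/\norm[\ell^2]{g}^2$ satisfies
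\begin{equation}\label{eq:pi}
\pi\le4\alpha^{-2}\mu.
\end{equation}

Let $\Theta$ be the set of frequencies $\theta\in(\R/\Z)^{n\times d}$ having an entry at distance at least $1/q_2$ from $\Z$. If this entry is in the column $\theta_j$, and $u_1,\ldots,u_d$ are the columns of $U$, then \eqref{eq:mus} gives
\begin{equation}
\E_U\lvert\hat\nu_U(\theta)\rvert^2\le\E_U\prod_{b=1}^d\left\lvert\frac{1+e(\langle u_b,\theta_j\rangle)}{2}\right\rvert^2\le\left(\frac12+\frac18\right)^d.
\end{equation}
By Parseval's identity and Markov's inequality, with high probability
\begin{equation}
\int_\Theta\lvert\hat g\rvert^2\le n(5/8)^d\alpha=o(\norm[\ell^2]{g}^2),
\end{equation}
where we used that $\frac1{240}\log\frac85>10^{-3}$. If $K$ is an integer matrix with $\norm[1]{K}\le n^{985}$, then $e(\langle\theta,K\rangle)=1+O(n^{-5})$ outside $\Theta$. For such $K$ we obtain
\begin{equation}
\pi\left(\{X:X+K\notin A+U\Z^{d\times d}\}\right)\le\frac{\norm[\ell^2]{g(\cdot+K)-g}^2}{\norm[\ell^2]{g}^2}=o(1).
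\end{equation}
A matrix $K\sim\mu_\sigma^{n\times d}$ satisfies $\norm[1]{K}\le n^{985}$ with high probability. Averaging over $K$ gives $\pi(A_U)\ge1/2$, and \eqref{eq:pi} implies $\mu(A_U)\ge\alpha^2/8\ge e^{-3cn}$.
\end{proof}

\begin{theorem}\label{thm:orthogonal}
There is an absolute constant $c>0$ such that for all sufficiently large $n=240d$, every $A\subseteq\Z^{n\times d}$ with $\mu(A)\ge e^{-cn}$ contains matrices $X,Y$ with $X^\T Y=0$.
\end{theorem}
\begin{proof}
With $\eta$ and $T$ as in Lemma~\ref{lem:spread}, let $c=\eta^2T/(48n)$, an absolute constant smaller than $10^{-3}$. Take independent $U_1\sim\mu_{q_1}^{n\times d}$, $U_2\sim\mu_{q_2}^{n\times d}$, $K\sim\mu_\sigma^{n\times d}$, and an $n\times d$ Gaussian matrix $G$.

By Lemma~\ref{lem:filling}, with high probability the set $A'=\{x\in\R^{n\times d}:\round{Qx}\in A_{U_2}\}$ has Gaussian measure at least $e^{-3cn}=e^{-\eta^2T/16}$. Condition on such a $U_2$ and apply Lemma~\ref{lem:steering} to $A'$ with $E=U_1\R^{d\times d}$ and $\delta=1/Q$. With high probability there are $x\in A'$ and $V\in\R^{d\times d}$ with $\norm[2]{QG+U_1V-Qx}\le1$, and moreover $\norm[2]{U_1}\le q_1n$. After rounding,
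\begin{equation}
\round{QG}+U_1\round V=\round{Qx}+\Delta,\qquad\round{Qx}\in A_{U_2},\qquad\norm[1]{\Delta}\le n^{974}.
\end{equation}
None of these matrices depends on $K$, and adding $\Delta$ changes the distribution of $K$ by at most $\norm[1]{\Delta}/\sigma=o(1)$. By the definition of $A_{U_2}$, with probability at least $0.99-o(1)$ the matrix $X'=\round{QG}+K$ satisfies
\begin{equation}
X'+U_1\round V\in A+U_2\Z^{d\times d}.
\end{equation}

Let $\mathcal B$ be the set of integer $n\times D$ matrices whose column space contains the column space of some element of $A$. We have shown that the block matrix $(X'\mid U_1\mid U_2)$ lies in $\mathcal B$ with probability at least $0.99-o(1)$. Its distribution is $o(1)$-close to $\mu_\Sigma$ for $\Sigma=QI_d\oplus q_1I_d\oplus q_2I_d$, because $\E\norm[1]{K}=o(Q)$. By Proposition~\ref{prop:pairs}, two elements of $\mathcal B$ have orthogonal column spaces, and therefore so do two elements of $A$.
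\end{proof}

\begin{corollary}\label{cor:grassmann}
The orthogonality graph on the $d$-dimensional subspaces of $\R^n$ has chromatic number $2^{\Theta(n)}$, uniformly over all integers $n$ and $d$ with $1\le d\le n/240$.
\end{corollary}
\begin{proof}
The upper bound is Proposition~\ref{prop:upper}. For the lower bound, let $d'=\lfloor n/240\rfloor\ge d$ and $n'=240d'$, and regard $\R^{n'}$ as a subspace of $\R^n$. Given a proper coloring, give each integer $n'\times d'$ matrix of rank $d'$ the color of some $d$-dimensional subspace of its column space. These matrices have total probability $1-o(1)$ by \ref{it:singular}, and each color class has probability less than $e^{-cn'}$ by Theorem~\ref{thm:orthogonal}.
\end{proof}

\section{Measurements supported on a subspace}\label{sec:measurements}

It remains to verify the hypothesis of Lemma~\ref{lem:dilation} for the column space of a typical matrix, with a number of unitaries that does not depend on $n$. Averaging the projection onto this space over suitable unitaries gives approximately a multiple of the identity. We obtain the exact equality by a duality argument.

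We use the volume bound on nets: a subset of a ball of radius $R$ in a $k$-dimensional real normed space contains a $\delta$-net of size at most $(1+2R/\delta)^k$. The union bounds over these nets rely on the following estimate.
\begin{lemma}\label{lem:manysmall}
Let $b$ be sufficiently large, $a\le b/16$ and $j\ge1$. The probability that at least $j$ of the $a$ singular values of an $a\times b$ Gaussian matrix are less than $\sqrt b/2$ is at most $e^{-jb/50}$.
\end{lemma}
\begin{proof}
The vector of singular values $(s_i)$ is a $1$-Lipschitz function of the matrix in the Hilbert--Schmidt norm, hence so is $\varphi=(\sum_i(0.7\sqrt b-s_i)_+^2)^{1/2}$. By \ref{it:singular}, the median of $\varphi$ is $0$. The event in question implies $\varphi\ge0.2\sqrt{jb}$, and we apply \ref{it:concentration}.
\end{proof}

\begin{proposition}\label{prop:povm}
There is an absolute constant $M$ with the following property. Let $n=Mm$ be a multiple of $480M$, let $X\sim\mu$, and divide the rows of $X$ into blocks $X_1,\ldots,X_M\in\Z^{m\times d}$. With high probability $X$ has rank $d$, $\norm[\infty]{X}\le n^{1001}$, and there is a positive semidefinite $d\times d$ matrix $C$ such that
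\begin{equation}\label{eq:povm}
\sum_{a=1}^MX_aCX_a^\T=I_m.
\end{equation}
\end{proposition}
\begin{proof}
Write $\hat X=X/Q=G+\Delta$ with $G$ Gaussian and $\norm[2]{\Delta}\le1$, and identify $\R^n$ with $\R^M\otimes\R^m$. For a real symmetric $m\times m$ matrix $h$, put $Z(h)=\hat X^\T(I_M\otimes h)\hat X$. Set
\begin{equation}
\beta=64\cdot240,\quad\ell=2\beta+1,\quad L=40000\,\ell,\quad\rho_0=\left\lfloor\frac m{4000\,\ell}\right\rfloor,\quad j=\left\lfloor\frac{M\rho_0}8\right\rfloor.
\end{equation}
For large $n$ we have $j\ge n/L$ and $\rho_0/2\ge m/L$. The constant $M>\beta L$ will be chosen large in terms of $\beta$, $\ell$ and $L$. We first show that the following hold with high probability.
\begin{enumerate}
\item\label{it:norm} The singular values of $\hat X$ lie in $[\sqrt n/2,2\sqrt n]$, and $\norm{\sum_a\hat X_a\hat X_a^\T-MdI_m}\le n$.
\item\label{it:lowrank} For every $1\le\rho\le\rho_0$ and every isometry $F:\R^k\to\R^m$ with $k\le\ell\rho$, fewer than $M\rho$ of the $Mk$ singular values of $(I_M\otimes F)^\T\hat X$ are less than $\sqrt d/4$.
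\item\label{it:highrank} If $\norm h\le L$ and $h$ has at least $\rho_0/2$ eigenvalues of absolute value at least $1/4$, then $Z(h)$ has at least $2j$ singular values that are at least $d/64$.
\end{enumerate}

\ref{it:norm}: Both parts follow from \ref{it:singular}. For the second, the $m\times Md$ matrix $(\hat X_1\mid\cdots\mid\hat X_M)$ has singular values within $3\sqrt m$ of $\sqrt{Md}$, and $6\sqrt{nd}+9m\le n$. The first part also gives the assertions about the rank and the entries of $X$.

\ref{it:lowrank}: For fixed $F$, the matrix $(I_M\otimes F)^\T G$ is Gaussian with $Mk\le d/16$ rows. By Lemma~\ref{lem:manysmall}, it has fewer than $M\rho$ singular values below $\sqrt d/2$, except with probability $e^{-M\rho d/50}=e^{-M^2m\rho/12000}$. The isometries have a $\frac1{200}$-net in the operator norm of size at most $401^{m\ell\rho}$. If $M$ is large, the union bound over $\rho$, $k$ and the nets gives $o(1)$. Passing from $G$ to $\hat X$ and from the net to an arbitrary $F$ changes the singular values by at most $1+\sqrt n/100<\sqrt d/4$.

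\ref{it:highrank}: Fix such an $h$, put $H=I_M\otimes h$, and split $G=(G'\mid G'')$ into two blocks of $b=d/2$ columns. Let the columns of $F$ be $4j$ orthonormal eigenvectors of $H$ with eigenvalues of absolute value at least $1/4$. Note that $4j\le b/16$. By Lemma~\ref{lem:manysmall} applied to $F^\T G''$, except with probability $e^{-jb/50}$ the matrix $F^\T HG''$ has $3j$ singular values at least $\sqrt b/8$, and then so does $HG''$. Let the columns of $F'$ be the corresponding left singular vectors of $HG''$. They are independent of $G'$, so the lemma also applies to $F'^\T G'$. Except with a further probability $e^{-jb/50}$, the matrix $G'^\T HG''$ thus has $2j$ singular values at least $b/16=d/32$. The same is then true of $G^\T HG$, which contains it as a submatrix.

The admissible matrices $h$ have a $10^{-5}$-net in the operator norm of size at most $(3\cdot10^5L)^{m^2}$, while $jb\ge M^2m^2/(480L)$. The union bound again gives $o(1)$ for large $M$. Passing to $\hat X$ and to an arbitrary $h$ changes the singular values by at most $O(L\sqrt n)+4\cdot10^{-5}n<d/64$.

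Assume now that \ref{it:norm}--\ref{it:highrank} hold and that \eqref{eq:povm} has no positive semidefinite solution. The matrices $\sum_aX_aCX_a^\T$ with $C\ge0$ form a convex cone, which is closed because $X$ has rank $d$. Separating $I_m$ from it, we find a symmetric $h$ with
\begin{equation}
Z(h)\ge0,\qquad\tr h<0,\qquad\tr\lvert h\rvert=m.
\end{equation}
By \ref{it:norm},
\begin{equation}\label{eq:smalltrace}
\tr Z(h)\le Md\tr h+n\tr\lvert h\rvert\le\frac{n^2}M.
\end{equation}

Write $h=h_+-h_-$ for the decomposition into positive and negative parts, and let $\lambda_1\ge\cdots\ge\lambda_m\ge0$ be the eigenvalues of $h_-$. We claim that if $\rho\le\rho_0$ and $\lambda_\rho>0$, then more than $(\ell-1)\rho$ eigenvalues of $h$ exceed $\lambda_\rho/\beta$. Suppose not. Let $S_-$ be spanned by orthonormal eigenvectors of $h$ for $-\lambda_1,\ldots,-\lambda_\rho$, and let $S$ be spanned by $S_-$ and the eigenvectors with eigenvalue above $\lambda_\rho/\beta$. Then $\dim S\le\ell\rho$. Consider $\hat X$ followed by the projection onto $\R^M\otimes S$. By \ref{it:lowrank}, its left singular vectors with singular value at least $\sqrt d/4$ span a subspace of codimension less than $M\rho$ in $\R^M\otimes S$. This subspace contains a unit vector $y\in\R^M\otimes S_-$. Hence there is $z$ with $\norm z\le4/\sqrt d$ such that $w=\hat Xz$ projects to $y$. As $\norm w^2\le64n/d=\beta$, we get
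\begin{equation}
z^\T Z(h)z=w^\T(I_M\otimes h)w\le-\lambda_\rho+\frac{\lambda_\rho}\beta\left(\norm w^2-1\right)<0,
\end{equation}
a contradiction that proves the claim.

Grouping the largest eigenvalues of $h$ into blocks of $\ell-1=2\beta$, the claim gives
\begin{equation}
2\sum_{\rho\le\rho_0}\lambda_\rho\le\tr h_+\le\tr h_-.
\end{equation}
Since $\tr h_-\ge m/2$, it follows that $\sum_{\rho>\rho_0}\lambda_\rho\ge m/4$, and therefore $\lambda_{\rho_0}\ge1/4$. Let $h'$ be obtained from $h$ by replacing the eigenvalues of absolute value above $L$ with $0$. At most $m/L\le\rho_0/2$ eigenvalues change, so \ref{it:highrank} applies to $h'$. The difference $Z(h)-Z(h')$ has rank at most $n/L\le j$, hence $Z(h)$ has at least $j$ singular values that are at least $d/64$. As $Z(h)$ is positive semidefinite,
\begin{equation}
\tr Z(h)\ge\frac{jd}{64}\ge\frac{n^2}{\beta L}.
\end{equation}
This contradicts \eqref{eq:smalltrace}, because $M>\beta L$.
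\end{proof}

\begin{theorem}\label{thm:main}
There are absolute constants $k$ and $c'>0$ such that for every sufficiently large $N$ some graph $\Gamma$ on $N$ vertices has projective rank at most $240$ and satisfies
\begin{equation}
\chi_q(\Gamma)\le k,\qquad\chi_f(\Gamma)\ge\exp\left(c'\sqrt{\frac{\log N}{\log\log N}}\right).
\end{equation}
\end{theorem}
\begin{proof}
Let $n$ be a large multiple of $480M$. The vertices of $\Gamma_n$ are the matrices $X\in\Z^{n\times d}$ that satisfy the conclusions of Proposition~\ref{prop:povm}, and $X,Y$ are adjacent if $X^\T Y=0$. There are at most $(2n^{1001}+1)^{nd}=e^{O(n^2\log n)}$ vertices. Their total probability under $\mu$ is at least $1/2$, while every independent set has probability less than $e^{-cn}$ by Theorem~\ref{thm:orthogonal}. Therefore $\chi_f(\Gamma_n)\ge e^{cn}/2$.

The complex column spaces $W_X$ form an $(n,d)$-representation of $\Gamma_n$. Let $V_1,\ldots,V_{M^2}$ be the Weyl operators (products of powers of the cyclic shift and the clock matrix) on the first factor of $\C^M\otimes\C^m$. For every block matrix $B=(B_{ab})$ they satisfy $\sum_jV_jBV_j^*=M\,I_M\otimes\sum_aB_{aa}$. With $C$ as in \eqref{eq:povm}, the operators
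\begin{equation}
A_{X,j}=\frac1MV_jXCX^\T V_j^*
\end{equation}
are thus positive semidefinite, sum to the identity, and have ranges in $V_jW_X$. Lemma~\ref{lem:dilation}, with $J=M^2$ and $p=1/240$, bounds $\chi_q(\Gamma_n)$ by an absolute constant.

Given $N$, we can choose $n=\Omega(\sqrt{\log N/\log\log N})$ so that $\Gamma_n$ has at most $N$ vertices. Adding isolated vertices completes the proof.
\end{proof}

\begin{remark}
The quantum coloring of $\Gamma_n$ acts in dimension $n^{O(1)}$, so it uses $O(\log\log N)$ qubits of entanglement. By Proposition~\ref{prop:upper}, every representation of $\Gamma_n$ by subspaces, even by lines, needs an ambient space of dimension $\Omega(n)$. The representation by column spaces is therefore the smallest possible up to a constant factor.
\end{remark}

Corollary~\ref{cor:grassmann} determines the growth of the chromatic number in terms of the dimension. The square root in Theorem~\ref{thm:main} appears because each of our subspaces is described by $\Theta(n^2)$ integers. We do not know if a much smaller family of subspaces can have the same property.
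\begin{problem}
Are there graphs on $N$ vertices with bounded quantum chromatic number and chromatic number $N^{\Omega(1)}$?
\end{problem}

\end{document}
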